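\documentclass{amsart}
\usepackage{amssymb,enumerate}
\usepackage[colorlinks]{hyperref}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\D}{\mathrm{Diff}}
\newcommand{\Co}{\mathrm{Cont}}
\newcommand{\AC}{\mathrm{AlmCont}}
\newcommand{\slk}{\mathrm{sl}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{quest}{Question}

\title[Infinite Generation and Overtwisted Contact Geometry]{Infinitely Generated Homotopy Groups in Overtwisted Contact Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

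\begin{abstract}
Taylor showed that the homotopy groups of the space of almost contact structures split off from those of the space of overtwisted contact structures. We show that the complementary summand can be infinitely generated in every degree above two, already on the \(3\)-sphere. For one overtwisted contact structure on \(S^3\), the universal cover of its component retracts onto arbitrarily large wedges of \(3\)-spheres. Consequently \(\pi_k\) of its contactomorphism group is not finitely generated for any \(k\geq 2\), and has infinite rank when \(k\) is even.
\end{abstract}

\maketitle

\section{Introduction}

In 1989, Eliashberg \cite{El89} proved that contact structures on a closed \(3\)-manifold \(M\) which share a fixed overtwisted disk satisfy the parametric \(h\)-principle. Borman, Eliashberg and Murphy \cite{BEM} extended this to all dimensions. Much less is known about the map \(\Co^{OT}(M)\to\AC(M)\) from all overtwisted contact structures to almost contact structures. This is the map that governs the contactomorphism group \(\cC(M,\xi)\), whose determination for overtwisted \(3\)-manifolds is Problem 31 of \cite{EN}.

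Taylor \cite{Taylor} proved that this map has a section up to homotopy, and used the section to find infinite cyclic subgroups of \(\pi_k\cC(M,\xi)\); see also \cite{FG}. Fern\'andez \cite{Fer} proved that in dimension three it is a weak equivalence on the components whose Euler class violates the Bennequin--Eliashberg inequality. In the other direction, Chekanov and Vogel \cite{Vogel} found a formally trivial, non-contractible loop of overtwisted structures on \(S^3\), and further one-parameter phenomena appear in \cite{FM}. Since the homotopy groups of \(\AC(M)\) are finitely generated, one is led to the following question.

\begin{quest}
How large is the complement of Taylor's summand in \(\pi_k\Co^{OT}(M)\)? Does the \(h\)-principle hold in high degrees, or rationally, or at least up to finitely generated groups?
\end{quest}

We show that each of these weakened \(h\)-principles is false. Let \(\zeta\) be the contact structure on \(S^3\) supported by the negative Hopf band. It has \(d_3=\frac12\), and it is the structure studied in \cite{Vogel}. Let \(\Co(S^3,\zeta)\) be its component in the space of contact structures.

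\begin{thma}
For every \(r\), the wedge of \(r\) copies of \(S^3\) is a retract up to homotopy of the universal cover of \(\Co(S^3,\zeta)\).
\end{thma}

The contactomorphism group of the tight \(3\)-sphere has the homotopy type of \(U(2)\) \cite{EM}. The \(h\)-principle would predict that \(\cC(S^3,\zeta)\) has the rational homotopy groups of \(U(2)\), and the subgroup fixing an overtwisted disk does have finitely generated homotopy groups \cite{Dym2}. The whole group is very different.

\begin{thmb}
For every \(k\geq 2\), the group \(\pi_k\cC(S^3,\zeta)\) is not finitely generated. It has infinite rank whenever \(k\geq2\) is even. The same holds for an overtwisted contact structure on each lens space \(L(p,p-1)\) with \(p\) odd.
\end{thmb}

The proof uses no gauge theory or holomorphic curves. Following Giroux \cite{Gi00} and Vogel \cite{Vogel}, we sweep out \(S^3\) by spheres and study the \emph{wall} of contact structures for which some sphere is tight on both sides. A generic such sphere carries two retrograde connections, a configuration that is central in \cite{Vogel}. The main new step is a structure theorem valid for any number of retrograde connections (Theorem \ref{Axis}). It finds on every such sphere a source and a sink which span a transverse unknot of self-linking number \(+1\). The positions of these sources define maps from the wall to \(S^2\), and the retraction in Theorem A is obtained by suspending them.

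\begin{remark}
One step of the proof (Theorem \ref{Heights} together with Lemma \ref{Flexible}) maps \(\pi_1\Co(S^3,\zeta)\) onto the infinite dihedral group. This is incompatible with the statement in \cite{Vogel} that \(\pi_0\cC(S^3,\zeta)\cong\bZ/2\oplus\bZ/2\), which is the abelianization of that group. We therefore prove this step in full, without using the classification results of \cite{Vogel}.
\end{remark}

\subsection*{Overview of the paper}
Section Two defines the wall and attaches a planar diagram to each of its points. Section Three proves the structure theorem for these diagrams. Section Four constructs an integer valued height that records wall crossings. Theorem A is proved in Section Five, and Theorem B in Section Six.

\section{Level Spheres and Planar Diagrams}

Contact structures are positive and cooriented. We use freely the theory of convex surfaces and bypasses \cite{Gi91,Gi00,Honda}, the Bennequin inequality and the uniqueness of tight structures on the ball \cite{El92}, and the equivalence \(\D^+(S^3)\simeq SO(4)\) \cite{Hatcher}.

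Write points of \(S^3\subset\bC^2\) as \((z_1,z_2)=(e^{i\theta_1}\cos\rho,e^{i\theta_2}\sin\rho)\). Our model for \(\zeta\) is the \(T^2\)-invariant structure
\[\zeta=\ker\big(\cos f(\rho)\,d\theta_1+\sin f(\rho)\,d\theta_2\big),\]
where \(f=\rho^2\) near \(0\), \(f'>0\) on \((0,\frac\pi2)\), and \(f(\frac\pi2-\rho)=\frac{3\pi}2-f(\rho)\). It has the following properties.
\begin{enumerate}[(M1)]
\item It is a half Lutz twist of the standard structure along a Hopf fiber, so its Hopf invariant is \(\pm1\).
\item The circles \(c_1=\{z_2=0\}\) and \(c_2=\{z_1=0\}\) are transverse unknots with \(\slk=+1\). Their complement is tight, and the planes turn through \(\frac{3\pi}2\) in it.
\item The Legendrian unknot \(\{z_1=z_2\}\) has tight complement \cite{Dym1,EF}.
\end{enumerate}

Put \(X=\Co(S^3,\zeta)\). The \emph{levels} are the spheres \(\{\operatorname{Re}z_1=t\}\), and we identify the complement of the two poles with \(S^2\times(-1,1)\).

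\begin{definition}
Let \(U\subset X\) be the open set of structures for which both open sides of some level are overtwisted. The \emph{wall} is \(Z=X\setminus U\).
\end{definition}

For \(\xi\in Z\), the highest level whose lower open side is tight has both open sides tight. No other level has this property, for otherwise a convex sphere between the two would cut \(\xi\) into tight balls. We call it the \emph{critical level}. Tightness of a closed ball is an open condition, so the critical level depends continuously on \(\xi\).

A leaf of a characteristic foliation is \emph{retrograde} if it runs from a negative singular point to a positive one. We need two consequences of transversality.
\begin{enumerate}[(G1)]
\item In a generic finite-dimensional family, all singular points and closed leaves on all levels have finite multiplicity.
\item In a generic two-parameter family, no level has four or more retrograde leaves, and only countably many have three.
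\end{enumerate}
For (G2), note that separatrices vary differentiably along each stratum on which the multiplicities of the singular points are constant, and that distinct retrograde leaves can be broken independently. From now on we delete from \(X\) the points of \(Z\) whose critical level violates (G1). This does not change the weak homotopy type.

\begin{definition}
A \emph{source mark} on a level is a closed disk on which \(\xi\) is positively transverse to \(\partial_t\), and on which the characteristic foliation has positive divergence and exits transversely through the boundary. \emph{Sink marks} are defined by reversing the signs. The \emph{line} of a mark is a short vertical segment through a point of it.
\end{definition}

Every singular point of index one lies in a mark. Marks persist under small changes of \(\xi\) and of the level.

\begin{definition}
Consider a connected \(6\)-valent graph in \(S^2\) (a circle, if it has no vertices) whose complementary \emph{regions} are alternately positive and negative. Suppose the corners at each vertex are labeled counterclockwise by
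\[w,\ b',\ a,\ w',\ b,\ a',\]
with \(w,a,b\) positive. We use the same letters for the regions containing these corners. We call \(w,w'\) the \emph{anchors} of the vertex and the other four its \emph{ends}. A region is \emph{free} if it is not the anchor of any vertex.

A \emph{state} \(s\) assigns \(0\) or \(1\) to each vertex. The \(0\)-smoothing joins \(w\) to \(a\) and \(w'\) to \(a'\), and the \(1\)-smoothing joins \(w\) to \(b\) and \(w'\) to \(b'\). Let \(\Gamma_s\) be the resulting multicurve, and let \(T_s\) be the graph on the positive regions with an edge \(wa\) or \(wb\) for each vertex. The state is \emph{tight} if \(\Gamma_s\) is connected, or equivalently if \(T_s\) is a tree. The labeled graph is a \emph{diagram} if the two constant states, also written \(0\) and \(1\), are tight.
\end{definition}

We orient the pictures so that changing a vertex from \(0\) to \(1\) is a bypass attachment. A diagram \(G\) thus defines a contact \emph{layer} \(L(G)\cong S^2\times[0,1]\), made of disjoint bypasses leading from \(\Gamma_0\) to \(\Gamma_1\). The definition is symmetric under exchanging the two signs.

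\begin{lemma}\label{Diagram}
Let \(\xi\in Z\), and fix finitely many marks on its critical level \(S\). Then \(S\) has arbitrarily small neighborhoods of the form \(L(G)\), where \(G\) has one vertex for each retrograde leaf. Each mark lies in a region of its own sign, and its line misses the bypasses. A free positive (negative) region is a repelling (attracting) disk containing only positive (negative) singular points. In particular it contains a mark.
\end{lemma}

\begin{proof}
A positive singular point has at most two incoming leaves, so there are finitely many retrograde leaves \(\lambda_i\). Near a flow box we may write \(\xi=\ker(dz-\tau\,dx)\) and \(S=\{\tau=0\}\). Hence pushing \(S\) up or down in the box changes the holonomy by any \(C^0\)-small diffeomorphism moving points to one side or to the other.

There is no closed leaf, and no polycycle with a return map. Otherwise the return map would move some point, by (G1). A push concentrated near the cycle would make the return map, or its inverse, move the points nearest the cycle in the opposite direction. This creates a closed leaf that survives small perturbations, and hence an overtwisted disk on one open side of \(S\). By the Poincar\'e--Bendixson theorem, every leaf therefore joins two singular points.

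Choose small disjoint flow boxes \(B_i\) around interior points of the \(\lambda_i\), away from the marks. The leaves leaving \(B_i\) just to the left of \(\lambda_i\) follow a broken leaf. It may run along other \(\lambda_j\), but it cannot return to \(\lambda_i\). The same holds on the right. So the left widths, and separately the right widths, can be chosen inductively with the following property: the entry side of each box is divided into three intervals, and all leaves coming from a negative singular point or from another box enter through the middle one. Divide each exit side into three intervals too, with \(\lambda_i\) in the middle.

Work in the complement of the boxes. Let \(K_+\) consist of the source marks, the positive singular points with their incoming leaves, and the backward orbits of the outer entry intervals. Let \(K_-\) consist of the sink marks, the negative singular points with their outgoing leaves, and the forward orbits of the outer exit intervals. These sets are disjoint. Giroux's construction \cite{Gi91} gives a transverse contact vector field outside the boxes, whose dividing arcs separate \(K_+\) from \(K_-\) and meet each \(\partial B_i\) in six points. Collapsing the boxes to points gives \(G\).

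Now push \(S\) down in every box. Choose the holonomy to compress the negative entry interval strongly into an outer exit interval, and to stretch a tiny part of an outer entry interval over the positive exit interval. The contact vector field then extends over the boxes. The resulting convex sphere can be pushed into the lower open side, so its dividing set is connected. The same applies to pushing up. After Legendrian realization of curves around the boxes, the two spheres differ across disjoint tight balls, each lying between two different dividing sets with six endpoints. Each such ball is a single bypass. The statement about free regions is clear from the construction.
\end{proof}

Let \(x\) be a positive region and \(y\) a negative region of a diagram \(G\). Cap off \(L(G)\) with two tight balls. Join the vertical transverse lines over \(x\) and \(y\) by a boundary-parallel transverse arc in each ball, choosing the arcs to maximize the self-linking number of the resulting unknot \(c(x,y)\). Define \(q(x,y)\in\bZ\) by
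\[\slk\, c(x,y)=-1-2q(x,y).\]
The function \(q\) is additive under stacking layers, and it is nonnegative for tight layers by the Bennequin inequality. We call \((x,y)\) an \emph{axis} if \(q(x,y)=-1\), and we call a region \emph{valid} if it belongs to an axis. The same words apply to marks.

\section{Diagrams of Weight One}

Fix a positive region \(x\) of a diagram, the \emph{root}, and orient \(T_0\) and \(T_1\) away from it. Each vertex gives an edge of both trees. Draw an \emph{arrow} through the vertex from the corner at the head of the first edge to the corner at the head of the second, unless both corners are \(w\). An arrow has type \(ab\), \(wb\) or \(aw\). Every positive region other than the root is the head of exactly one edge in each tree, so the arrows form disjoint simple closed curves, the \emph{cycles} of \(x\).

The anchor of an \(ab\) arrow is on its left, and the unused positive end of any other arrow is on its right. A cycle \(C\) is \emph{negative}, \(\epsilon(C)=-1\), if the root is on its left. Otherwise it is \emph{positive}, \(\epsilon(C)=1\). Its \emph{inside} is the side away from the root, and \(n(C)\) is its number of \(ab\) arrows. A \emph{gate} of a negative cycle is an \(ab\) arrow whose anchor is not on the cycle. Every negative cycle has a gate, since otherwise a path in \(T_0\) from the cycle to the root could never get outside.

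\begin{lemma}\label{Formula}
Up to a universal sign, the Hopf invariant of the capped layer \(L(G)\) is the \emph{weight}
\[\omega(G)=\sum_C\big(n(C)+\epsilon(C)\big),\]
a sum of nonnegative terms. Moreover \(q(x,y)=-\sum\epsilon(C)\), summed over the cycles of \(x\) that have \(y\) inside.
\end{lemma}

\begin{proof}
Realize \(L(G)\) by a family of characteristic foliations whose positive singular points are a source in each positive region and a saddle for each vertex. Remove the line over the root, so that the levels become planes. Below the layer, eliminate each saddle against the head of its edge in \(T_0\). Above the layer do the same with \(T_1\). The points of positive tangency now form a link \(P\). It is a Pontryagin link for the plane field, framed by the derivative of a vector field directing the foliations.

A vertex without an arrow gives a component that is removed by the elimination lemma. The other components project to the cycles, so they are unlinked from each other. If the vector field is measured against the tangent of \(C\), the framing number of the component over \(C\) is a sum of local terms, one for each arrow and depending only on its type. Returning to the constant frame of the plane adds \(\lambda\epsilon(C)\), for a universal sign \(\lambda\).

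The Hopf invariant vanishes if all states are tight. Apply this to the diagram with one vertex, rooted at its anchor. It has one cycle, which is negative and consists of one \(ab\) arrow, so the local term of an \(ab\) arrow is \(\lambda\). Next insert into this cycle a vertex with \(a=b\), as an arrow of type \(wb\) or \(aw\). All states remain tight, so the other two local terms vanish. This proves the first formula.

The Euler class is dual to \(2[P]\). Hence \(\slk\,c(x,y)+1\) is twice the linking number of \(P\) with the line over \(y\), up to a universal sign. The sign is fixed by the diagram with one vertex, for which \(q\geq0\).
\end{proof}

In particular the weight is independent of the root, symmetric in the two signs, and additive under stacking. By (M1), \emph{the diagram of every point of \(Z\) has weight one}. Also \(q(x,y)=0\) if \(x\) and \(y\) share an edge.

\begin{lemma}\label{Descent}
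For every region there is a free region of the same sign at which all values of \(q\) are no larger.
\end{lemma}

\begin{proof}
Consider a vertex. Changing the root from \(a\) to \(w\) changes the sum of the cycles by one simple closed curve, formed by the edge \(wa\) and the path from \(a\) to \(w\) in \(T_1\). So \(q(w,\cdot)-q(a,\cdot)\) takes at most two values. It is \(0\) at \(b'\), which is adjacent to both \(w\) and \(a\). It is \(1\) at \(w'\), because for the root \(w\) the vertex is an \(ab\) arrow. Thus \(q(a,\cdot)\leq q(w,\cdot)\), and likewise \(q(b,\cdot)\leq q(w,\cdot)\).

Among the regions reached from a given one by passing repeatedly from anchors to ends, one is free, since otherwise \(T_0\) would have as many edges as vertices on that set. The negative case is symmetric.
\end{proof}

If \(s<s'\) are tight states, then smoothing the vertices where they agree gives a diagram leading from \(\Gamma_s\) to \(\Gamma_{s'}\). A maximal chain of tight states cuts \(L(G)\) into such diagrams, which we call \emph{steps}. Two kinds of step will matter.
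\begin{itemize}
\item A \emph{simple step} has one vertex, with \(a=b\) and \(a'=b'\). It is a trivial bypass. Here \(q(w,w')=1\), and \(q=0\) otherwise.
\item A \emph{double step} has two vertices joined by six edges. The six regions are, in cyclic order, \(w,v_2',v_1,w',v_2,v_1'\), and both vertices have anchors \(w,w'\). We call \(v_i,v_i'\) the \emph{tips}. Here \(q(v_i,v_i')=-1\), \(q(w,w')=1\), and \(q=0\) otherwise. Each of the two intermediate states consists of three parallel circles, cutting off the disks \(v_i\) and \(v_i'\) for one value of \(i\).
\end{itemize}

\begin{lemma}\label{Steps}
If \(\omega(G)=1\), every maximal chain consists of one double step and some simple steps. If \(\omega(G)=0\) and \(G\) has a vertex, then \(G\) has a vertex with \(a=b\) and a vertex with \(a'=b'\).
\end{lemma}

\begin{proof}
Consider a step with \(m\) vertices. The vectors \(A_i=a_i-w_i\), and also the vectors \(B_i=b_i-w_i\), are bases of the reduced \(0\)-chains on the positive regions. All proper principal minors of the transition matrix vanish, since no intermediate state is tight. So its directed graph has no cycle shorter than \(m\), and after renumbering \(B_i=\pm A_{i+1}\) cyclically. Consecutive edges \(A_i,A_{i+1}\) share the region \(w_i\). As they lie in a tree, all the \(w_i\) coincide. With this region as root there is one cycle, which is negative with \(m\) arrows of type \(ab\). So the step has weight \(m-1\), and the first claim follows.

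If \(\omega(G)=0\), all steps are simple. Then \(L(G)\) is tight, and so is every state. A simple step does not change the determinant of the edge vectors. Writing \(B_i=A_i+\sum_jN_{ij}A_j\), we find that all principal minors of \(I+N\) equal \(1\), so those of \(N\) vanish. The directed graph of \(N\) then has no cycle, and \(N\) has a zero row. This is a vertex with \(a=b\). The other sign is symmetric.
\end{proof}

Let \(\omega(G)=1\) and choose a maximal chain. Each tip is then a union of regions of \(G\). It contains a free region, since it spans a tree and contains no anchor of the double step. The function \(q\) of \(G\) is at least that of the double step. Thus \(q\geq-1\), and every axis lies in \(v_1\times v_1'\) or in \(v_2\times v_2'\). The simple steps could raise all these values to zero, and we must show that they do not.

Call \(G\) \emph{prime} if no vertex has \(a=b\) or \(a'=b'\).

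\begin{lemma}\label{Prime}
Let \(\omega(G)=1\). If \(G\) is prime, every root has exactly one cycle, which is either positive with no \(ab\) arrow, or negative with two \(ab\) arrows, both gates. If \(G\) is not prime, some region is a monogon.
\end{lemma}

\begin{proof}
For the first claim it suffices, by Lemma \ref{Formula}, to exclude a negative cycle with just one gate. The positive regions on or inside such a cycle span subtrees of \(T_0\) and \(T_1\) using the same vertices, and so form a diagram \(G_1\). If \(G_1\) has no vertices, the gate has \(a=b\). If it has vertices and weight zero, Lemma \ref{Steps} gives a vertex with \(a=b\).

Otherwise, smoothing the vertices of \(G_1\) leaves a diagram of weight zero that contains the gate. It has a vertex with \(a'=b'\). The negative regions of \(G\) in any one complementary face of \(G_1\) are already joined through the remaining vertices, since \(T_0\) stays a tree when \(G_1\) is collapsed. So the smoothing identifies no two of them, and \(a'=b'\) holds in \(G\).

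For the second claim, suppose a vertex \(p\) has \(a=b\). A loop through \(p\) and this region cuts \(G\) into two diagrams sharing only that region, where we count \(p\) on the side of \(w\). Rooting at the shared region shows that their weights add, so one side has weight zero. The same holds for \(a'=b'\). Choose an innermost disk of weight zero bounded by such a loop, say a positive one, and let \(G_1\) be its diagram.

If \(p\in G_1\), a vertex of \(G_1\) with \(a'=b'\) gives a smaller such disk. If \(p\notin G_1\) and \(G_1\) has vertices, one with \(a=b\) gives a smaller disk. So \(G_1\) has no vertices, and the anchor \(w'\) of \(p\) is a monogon.
\end{proof}

\begin{theorem}\label{Axis}
Every diagram of weight one has an axis. Moreover, it has a vertex \(g\), with negative ends \(a_g',b_g'\), such that every valid positive region \(x\) satisfies
\[\big(q(x,a_g'),\,q(x,b_g')\big)\in\{(-1,0),\,(0,-1)\}.\]
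If both values occur, then \(a_g'\) and \(b_g'\) lie in different tips, for any maximal chain.
\end{theorem}

\begin{proof}
\emph{First suppose \(G\) is prime.} Some positive region anchors two vertices. To see this, take a free root. If its cycle is positive, it has an \(aw\) arrow followed by a \(wb\) arrow, since it lies in neither tree. If its cycle is negative, the anchor of a gate also anchors a vertex without an arrow.

Take such a region \(c\) as the root. Its two vertices are \(ab\) arrows, so they are the gates \(g_1,g_2\) of a negative cycle \(C\). They cut \(C\) into two \emph{arcs}. Moving toward the root, \(T_0\) runs forward along \(C\), except that at a \(wb\) arrow it turns inside and continues until it meets \(C\) again. Likewise \(T_1\) runs backward, except that it turns inside at an \(aw\) arrow. We call these excursions \emph{detours}.

\emph{No detour returns to its own arc.} Otherwise take an innermost one that does, say in \(T_0\), leaving from a vertex \(e\). It cannot land behind \(e\), for then \(T_0\) would be trapped in the disk it cuts off. So it lands ahead, and cuts off a disk \(D\) on the side of the end \(b_e\). The ends \(b\) of all vertices along the detour lie on this same side, so neither tree leaves \(D\) across the detour. An arrow between \(b_e\) and the landing point would have its detour in \(D\), so the landing point is \(b_e\). The other vertices on the detour and in \(D\) form a diagram with no arrows for the root \(b_e\). If there are no such vertices, then \(a_e=b_e\). If there are, Lemma \ref{Steps} gives one with \(a=b\). Both contradict primeness.

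Call an arc \emph{plain} if it consists of some \(wb\) arrows followed by some \(aw\) arrows (possibly none of either), and call the region between them its \emph{middle}.

\emph{At least one arc is plain.} Suppose the arc from \(g_1\) to \(g_2\) has a region \(u\) entered by an \(aw\) arrow and left by a \(wb\) arrow. Let \(\beta\subset T_1\) and \(\alpha\subset T_0\) be the detours of these two arrows. Both cross to the second arc. For the root \(u\), its two vertices are the only \(ab\) arrows. If \(\alpha\) and \(\beta\) shared a region inside \(C\), the vertex it anchors would be a third. So \(\beta\) stays on the \(g_1\) side of \(\alpha\), and they can meet again only at their landing points.

There is no \(wb\) arrow between the landing point of \(\alpha\) and \(g_1\). Indeed the first one would send \(T_0\) back to the first arc at or before \(u\), and \(T_0\) would be trapped between the two detours. Similarly there is no \(aw\) arrow between \(g_2\) and the landing point of \(\beta\). Hence the second arc is plain. We also see that the paths from \(u\) to the root use \(g_1\) in \(T_0\) and \(g_2\) in \(T_1\).

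Let \(x\) be the middle of a plain arc. Its paths to \(c\) follow the arc in opposite directions. Moving the root to \(x\) erases the arrows of this arc and turns the gates into arrows of types \(wb\) and \(aw\). So the cycle of \(x\) is positive, and \(x\) forms an axis with any negative region inside it.

Now let \(x\) be any valid positive region. Its cycle is positive and has no \(ab\) arrow. Hence one of \(g_1,g_2\) is a \(wb\) arrow of it and the other an \(aw\) arrow. Exactly one of the negative ends of \(g=g_1\) is inside, and the type of the arrow says which. This gives the required values.

Suppose \(u\) exists as above and \(g_1\) has type \(aw\) for \(x\). Then the paths from \(x\) to \(c\) use \(g_2\) in \(T_0\) and \(g_1\) in \(T_1\). The first puts \(x\) strictly on the \(g_2\) side of \(\alpha\), and the second puts it strictly on the \(g_1\) side of \(\beta\), which is impossible. So both values occur only if both arcs are plain. In that case the two middles have opposite values and are the only free positive regions. They therefore lie in different tips, and so do \(a_g'\) and \(b_g'\).

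\emph{Now suppose \(G\) is not prime}, and argue by induction. By Lemma \ref{Prime} there is a monogon. It is an anchor of its vertex \(p\), since the constant states are tight. Changing \(p\) is then a simple step in every tight state. Let \(G'\) be the result of smoothing \(p\) to \(1\). Maximal chains of \(G\) induce maximal chains of \(G'\), and \(q\) agrees for \(G\) and \(G'\) away from the monogon. So \(G\) has an axis. Take the vertex \(g\) provided by \(G'\). Since \(q_G\geq q_{G'}\), valid regions remain valid in \(G'\). The only case left to check is that the monogon is a valid positive region \(w\).

In that case \(w\) has a positive cycle \(C\) that lies inside no other cycle. The vertex \(p\) is the only gate of a negative cycle \(C'\), and neither of \(C,C'\) is inside the other. Moving the root from \(w\) to \(b_p\) changes only arrows on or inside \(C'\). So \(q(w,\cdot)=q(b_p,\cdot)\) outside \(C'\), and \(b_p\) is valid with positive cycle \(C\). One negative end of \(g\) is inside \(C\), so both are outside \(C'\). Thus \(w\) has the same pair of values as \(b_p\).
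\end{proof}

Call a finite set of valid marks at \(\xi\in Z\) \emph{exact} if \(q\) agrees on it with the function \(q\) of the double step.

\begin{corollary}\label{Marks}
Let \(\xi\in Z\).
\begin{enumerate}[(a)]
\item There is a valid source mark. Any finite set of valid source marks can be enlarged, by one or two sink marks, to an exact set in which every source has a partner forming an axis with it.
\item If the critical level has at most three retrograde leaves, there is an exact set with one mark in each tip, in which some source and some sink lie in free regions sharing an edge.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), use whichever of \(a_g',b_g'\) are needed, and pass to free regions by Lemma \ref{Descent}. The values of \(q\) cannot drop below those of the double step.

For (b), suppose first that \(G\) is prime. A third vertex must carry an arrow of the root \(c\), as otherwise its anchor is a monogon. So both arcs are plain. Take their middles and the two negative regions between \(c\) and the arcs. All four are free, and each of the negative ones borders a middle.

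If \(G\) is not prime, it is a double step with one extra vertex, one of whose anchors is a monogon. The other anchor lies in at most one tip. So in one of the adjacent pairs \(v_1,v_2'\) and \(v_2,v_1'\), each tip is a single free region apart from the monogon. Mark these two regions, and use Lemma \ref{Descent} for the other two tips.
\end{proof}

\begin{lemma}\label{Persist}
If a set of marks is exact at \(\xi\in Z\), then the layer of \(\xi\), with its lines, is isomorphic to the layer of the double step. For \(\eta\in Z\) close to \(\xi\), a given axis of \(\xi\) is an axis of \(\eta\). If the marks are distributed among the tips of \(\eta\) as they are for \(\xi\), then they are exact at \(\eta\), and the layers of \(\xi\) and \(\eta\) differ by collars that are trivial relative to the lines.
\end{lemma}

\begin{proof}
If a simple step has \(q=0\) on all pairs of marks, one of its two monogons is unmarked. The bypass is then trivial in the complement of the lines, which proves the first claim. Choose the layer of \(\eta\) inside that of \(\xi\). The two collars between them are tight, so they are sequences of simple steps missing the lines. Hence \(q_\eta\leq q_\xi\). The remaining claims follow from the lower bound given by the double step of \(\eta\).
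\end{proof}

\section{Heights}

\begin{lemma}\label{Model}
The layer of the double step embeds in \((S^3,\zeta)\), with tight complementary balls, so that \(c_i\) meets it exactly in lines over \(v_i\) and \(v_i'\). Call the image \(L_0\).
\begin{enumerate}[(a)]
\item There are no disjoint overtwisted disks \(\Delta_1,\Delta_2\subset L_0\) such that \(\Delta_i\) meets \(c_1\cup c_2\) in a single transverse point, lying on \(c_i\).
\item If a contactomorphism \(\phi\) of \(\zeta\) preserves each of the two balls and each of the four lines, then a smooth isotopy from the identity to \(\phi\) gives a loop that is contractible in \(\AC(S^3)\).
\end{enumerate}
\end{lemma}

\begin{proof}
The sphere \(\{\operatorname{Im}z_1=\operatorname{Im}z_2\}\) contains the knot of (M3), so its open sides are tight. Keeping that knot on it, perturb it to satisfy (G1) and to meet each \(c_i\) at a source and a sink. These pairs are axes, since \(1=\slk(c_i)\leq-1-2q\) and \(q\geq-1\). If they lay in the same pair of tips, an intermediate state would give an overtwisted disk missing \(c_1\cup c_2\), contrary to (M2). So the double step of this sphere is the required layer.

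(a) Choose disjoint regular neighborhoods of \(c_i\cup\Delta_i\) whose boundary tori contain \(\partial\Delta_i\). These curves have twisting zero, so the tori can be made convex with meridional dividing curves. They cut the complement of \(c_1\cup c_2\) into three pieces, with twisting at least \(\pi\), \(\frac\pi2\) and \(\pi\). Twisting is an additive invariant of tight structures on \(T^2\times I\) \cite{Gi00,Honda}, so this contradicts (M2).

(b) The choice of isotopy is irrelevant, since \(\pi_1SO(4)\) is generated by a circle in \(T^2\). Make \(\phi\) the identity near the lines. The mapping class it induces on the four-punctured sphere fixes the punctures and preserves the two non-isotopic curves \(\Gamma_0,\Gamma_1\), so it is trivial. After rotating the tubes around the lines, Giroux flexibility makes \(\phi\) the identity near \(\partial L_0\). By \cite{El92} we can then make it the identity on the two balls. Now \(\phi\) is supported in a handlebody in the complement of \(c_1\cup c_2\), and is smoothly isotopic to the identity there.

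So the loop is supported in a copy of \(T^2\times I\) which embeds in the standard tight \(T^3\). By \cite{GK}, the fundamental group of the space of contact structures on \(T^3\), based at \(\ker(\cos z\,dx+\sin z\,dy)\), is generated by the loop \(z\mapsto z+2\pi s\). This loop is contractible among plane fields, since its Gauss maps lie in the equator. Finally, the restriction \(\mathrm{Map}(T^3,S^2)\to\mathrm{Map}(T^2,S^2)\) has a section, so the inclusion of its fiber is injective on \(\pi_1\). Hence our loop is contractible among plane fields on \(T^2\times I\) relative to the boundary.
\end{proof}

Each component of \(\AC(S^3)\simeq\mathrm{Map}(S^3,S^2)\) has fundamental group \(\bZ/2\). We call the induced double cover of \(X\) the \emph{formal cover}.

\begin{theorem}\label{Heights}
There is a bundle over \(X\) with fiber \(\bZ\) and structure group \(\mathrm{Isom}(\bZ)\), and a section \(h\) of it over \(U\), with the following properties.
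\begin{enumerate}[(a)]
\item A loop in \(U\) that is nontrivial in \(\AC(S^3)\) acts by reflection in \(h\).
\item Near a point of \(Z\) with two retrograde leaves, the values of \(h\) at the two perturbations realizing the intermediate states differ by one.
\end{enumerate}
\end{theorem}

\begin{proof}
Let \(\xi\in Z\) have at most three retrograde leaves, and choose marks as in Corollary \ref{Marks}(b). By Lemma \ref{Persist}, its layer \(L\) with the four lines is isomorphic to \(L_0\). This remains true for all \(\eta\) in a neighborhood \(O\) of \(\xi\) in \(X\). The marks form two pairs. We make two constructions on \(O\).

\emph{A choice of pair \(i\) determines a sheet \(e(i)\) of the formal cover.} Choose a contactomorphism from \(\zeta\) to \(\eta\) that takes \(L_0\) to \(L\), the lower ball to the lower ball, and the lines of \(c_1\) to those of the pair \(i\). An isotopy from the identity to it gives a path from \(\zeta\) to \(\eta\). By Lemma \ref{Model}(b), the endpoint of its lift to the formal cover is independent of the choices.

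\emph{A point \(\eta\in U\cap O\) determines a pair \(\sigma(\eta)\).} Take a level with both sides overtwisted. If \(O\) is small, each side contains a convex sphere with disconnected dividing set that is \(C^\infty\)-close to the critical level of \(\xi\). For otherwise a generic family of such spheres would cross only trivial bypasses, and that side would be tight. The dividing set cuts off at least one positive and one negative disk. Each of these disks contains a mark, since the complement of the lines in \(L\) is tight.

Some disk contains exactly one mark. If not, there would be just two disks, and at least three circles would separate the sources from the sinks. But the two free regions of Corollary \ref{Marks}(b) are still a repelling and an attracting disk joined by a leaf, and a leaf crosses the dividing set at most once. A disk with one mark yields an overtwisted disk that meets the lines once. By Lemma \ref{Model}(a), all such disks below the level and all such disks above it involve the same pair. Call it \(\sigma(\eta)\). It is independent of the level and locally constant.

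Now define a bundle over \(U\) by taking pairs \((e,n)\), with \(e\) a sheet of the formal cover and \(n\in\bZ\), subject to \((e,n)\sim(\bar e,-n)\). The bar denotes the other choice. Put \(h=(e,0)\). Over \(O\), take pairs \((i,n)\) subject to \((i,n)\sim(\bar\imath,1-n)\). Over \(U\cap O\), identify \((\sigma,n)\) with \((e(\sigma),n)\).

Let \(Z_2\subset Z\) be the set of points with two retrograde leaves. At \(\eta\in Z_2\cap O\), the two pairs of marks are axes. They lie in different tips, because the complement of the lines is tight. So Lemma \ref{Persist} applies. Each tip of \(\eta\) is a single free region, so changing the mark within a tip affects neither \(e\) nor \(\sigma\). Hence any two of the above constructions agree near each point of \(Z_2\), and they define a bundle over \(U\cup Z_2\).

By (G2), a generic disk in \(X\) leaves \(U\cup Z_2\) only at countably many points, each with three retrograde leaves. Subdivide the disk finely along lines avoiding these points. The monodromy around each small square is trivial, because the square lies in \(U\) or in one of the sets \(O\). So the monodromy is defined on \(\pi_1X\), and the bundle extends over \(X\). Property (a) holds by construction. Property (b) holds because the two intermediate states have different values of \(\sigma\).
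\end{proof}

We trivialize the bundle over the universal cover \(\widetilde X\) and call its elements \emph{heights}. We next assign heights to points of the wall.

A \emph{bad disk} is an embedded disk bounded by a transverse knot with \(\slk>0\). Every neighborhood of it is overtwisted. Call a nonempty set \(A\) \emph{flexible} if it is a disjoint union of bad disks and at most one transverse unknot with \(\slk>0\). For \(A\) empty or flexible, let \(X(A)\subset X\) consist of the structures with a given germ along \(A\). Let \(X'(A)\subset X(A)\) consist of those having a bad disk that lies in a level and misses \(A\). Bad disks persist on nearby levels, so \(X'(A)\subset U\). The next lemma is a variant of arguments in \cite[Section 4]{Taylor} and \cite{Fer}.

\begin{lemma}\label{Flexible}
The map from \(X'(A)\) to the corresponding space of plane fields is a weak equivalence. If \(A\) is flexible, so is the inclusion \(X'(A)\to X(A)\). Both statements hold in families in which \(A\) and its germ vary.
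\end{lemma}

\begin{proof}
Consider a disk of plane fields which near its boundary lies in \(X'(A)\), or in \(X(A)\) with \(A\) flexible. Near each boundary parameter there is an interval of disjoint bad disks missing \(A\). In the first case these lie on nearby levels. In the second they are parallel copies of a disk in \(A\), or slightly shrunken pages of the open book of the unknot. So finitely many pairwise disjoint bad disks serve for all boundary parameters. Over the interior, a homotopy of plane fields creates bad disks on levels, inside small disjoint balls.

Eliashberg's theorem holds relative to closed sets of parameters and of \(S^3\), and allows the overtwisted disk to change as long as the disks in use at any one parameter are disjoint \cite[Theorem 1.6]{BEM}. It deforms our family into \(X'(A)\), or \(X(A)\), relative to the boundary.
\end{proof}

For flexible \(A\), define \(h(\xi,A)\) by transporting \(h\) along a path in \(X(A)\) from \(X'(A)\) to \(\xi\). By the lemma this is well defined. It is unchanged when \(A\) is enlarged, and it is constant under continuous deformations of \((\xi,A)\). If \(A\) is a bad disk in a level, it equals \(h(\xi)\). The \emph{height of an axis} \((x,y)\) at \(\xi\in Z\) is \(h(\xi,c(x,y))\). Equivalently, it is the height of any bad disk in the layer that misses the two lines.

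\begin{lemma}\label{AxisHeight}
The height of an axis is locally constant on \(Z\). Axes in the same pair of tips have the same height, and axes in different pairs have heights differing by one. In particular \(h(\zeta,c_1)\) and \(h(\zeta,c_2)\) differ by one.
\end{lemma}

\begin{proof}
After an isotopy, the double step is realized by a level with two retrograde leaves. The intermediate state that cuts off \(v_2\) contains a bad disk around \(v_2\) that misses the marks in \(v_1\) and \(v_1'\), and symmetrically. The second claim now follows from Theorem \ref{Heights}(b), and the third from Lemma \ref{Model}. For the first, a bad disk in the layer of a nearby point of \(Z\) that misses the two lines also misses the unknot \(c(x,y)\) chosen for \(\xi\).
\end{proof}

Thus every valid mark has a height, which is locally constant and tells which tip contains it.

\section{Wedges of Spheres in the Space of Contact Structures}

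Let \(\widetilde Z\) be the preimage of the wall in \(\widetilde X\).

\begin{lemma}\label{Theta}
For each \(j\in\bZ\) there is a map \(\vartheta_j:\widetilde Z\to S^2\) with the following property. Let \(K\to\widetilde Z\) be a compact family, and let \(x:K\to S^2\) be a continuous choice of points interior to valid source marks. If all these marks have height \(>j\), then \(\vartheta_j|_K\simeq x\). If all have height \(\leq j\), then \(\vartheta_j|_K\simeq -x\).
\end{lemma}

\begin{proof}
By Corollary \ref{Marks}(a), there is a locally finite open cover of \(\widetilde Z\) with a valid source mark of constant height on the closure of each member. At each point, add sink marks that make all the sources present there exact. By Lemmas \ref{Persist} and \ref{AxisHeight}, these sinks work on a neighborhood. Refining, we obtain a locally finite cover \(\{O_\alpha\}\) in which each member carries one source and one or two sinks, and such that on each intersection \(O_I=\bigcap_{\alpha\in I}O_\alpha\) the union of the marks is exact.

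By Lemma \ref{Persist}, the isotopy classes of \(\Gamma_0\) and \(\Gamma_1\) in the complement of these marks are locally constant on \(O_I\). If all four tips are marked, these two curves fill the complement of the tips. They then determine the isotopy classes of the disks \(v_1\) and \(v_2\), which are therefore locally constant as well.

Call a source \emph{high} if its height is \(>j\), and \emph{low} otherwise. Define a space \(Y_I\) as follows.
\begin{itemize}
\item If the sources of \(I\) are all high or all low, a point of \(Y_I\) is a disk isotopic relative to the marks to the positive side of \(\Gamma_0\), together with an interior point.
\item Otherwise it is a pair of disjoint disks isotopic to \(v_1,v_2\), each with an interior point.
\end{itemize}
Each curve involved has marks on both sides, so \(Y_I\) is contractible \cite{Gramain}. For \(I\subset J\), forgetting marks, and if necessary one disk, gives a map \(Y_J\to Y_I\). So we can choose compatible maps from the dual cells of the nerve to the spaces \(Y_I\), by induction over the dual cells.

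Pull these back using a partition of unity. We obtain closed sets \(A^+\) and \(A^-\) covering \(\widetilde Z\), where the largest weight belongs to a high or a low source respectively. We also obtain maps \(p^\pm:A^\pm\to S^2\), given by the chosen points, which are distinct on \(A^+\cap A^-\). Extend them to neighborhoods on whose intersection they stay distinct, take a subordinate partition of unity \(\rho^\pm\), and put
\[\vartheta_j=\frac{\rho^+p^+-\rho^-p^-}{|\rho^+p^+-\rho^-p^-|}.\]

The homotopy class of \(\vartheta_j\) on any family is independent of the choices. Indeed, two systems of sinks for the same sources can be united, and two systems of sources can be united after choosing sinks for both. Over \(K\) we may therefore use only marks containing \(x\), and take \(x\) as the chosen point.
\end{proof}

We now construct the spheres. Let \(N=SO(4)/T^2\cong S^2\times S^2\) be the space of oriented great circles. It parametrizes the family \(g\zeta\), which we lift to \(\widetilde X\). By Lemma \ref{AxisHeight} we may normalize heights so that \(gc_2\) has height \(0\) and \(gc_1\) has height \(1\).

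For \(i=1,2\), Lemma \ref{Flexible} gives a homotopy \(F_i\) of this family which is constant near \(gc_i\) and ends in \(X'(gc_i)\). Running \(F_2\) backward and then \(F_1\) forward gives
\[F:N\times[0,1]\to\widetilde X,\]
whose two ends lie over \(U\) at heights \(0\) and \(1\).

Three spheres in \(N\) will be used. For \(i=1,2\), let \(N_i\) consist of those \(g\) for which \(gc_i\) passes through the poles. Let \(x_i:N_i\to S^2\) record the meridian along which \(gc_i\) goes up, and orient \(N_i\) by this diffeomorphism. Let \(N_0\) be the orbit of the centralizer \(G_0\cong U(2)\) of the circle \(\{(e^{is},e^{-is})\}\subset T^2\). It is one factor of \(S^2\times S^2\).

\begin{lemma}\label{Spheres}
\begin{enumerate}[(a)]
\item At every point of \(N_i\times[0,1]\) that \(F\) maps to the wall, \(x_i\) lies in a valid source mark. Its height is \(1\) for \(i=1\) and \(0\) for \(i=2\).
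\item The family \(N_0\) is null-homotopic in \(\AC(S^3)\).
\item \([N_1]-[N_2]=\pm2[N_0]\) in \(H_2(N)\).
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Over \(N_1\), the circle \(gc_2\) lies in the equatorial level and bounds a bad disk there. So \(F_2\) stays in \(U\). During \(F_1\), every level meets \(gc_1\) at a source, located at \(x_1\), and at a sink. On a critical level these form an axis, because \(\slk(gc_1)=1\). Its height is that of \(gc_1\). The case of \(N_2\) is symmetric.

(b) The plane field \(\ker(\cos^2\!\rho\,d\theta_1-\sin^2\!\rho\,d\theta_2)\) is \(G_0\)-invariant. In the coframe \((d\theta_1,d\theta_2,d\rho)\), this plane field and \(\zeta\) are given by two paths in \(S^2\) with the same endpoints. So they are homotopic through \(T^2\)-invariant plane fields, and this homotopy contracts \(N_0\).

(c) Up to orientation, \(N_1\) and \(N_2\) are the diagonal and the antidiagonal. So their difference is twice the class of one of the two factors. Evaluating the contact plane at the lower pole gives a map \(N\to S^2\). It has degree one on \(N_1\) and on \(N_2\), and degree zero on \(N_0\) by (b). Hence that factor is \(N_0\).
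\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemmas \ref{Spheres}(b) and \ref{Flexible}, the two ends of \(F|_{N_0\times[0,1]}\) bound balls in \(X'(\emptyset)\). Adding them gives a map \(s_0:S^3\to\widetilde X\).

By Lemma \ref{Flexible}, each end of \(F\) is also joined within \(X'(\emptyset)\) to a loop that is nontrivial in \(\AC(S^3)\). By Theorem \ref{Heights}(a), there are thus deck transformations that act on heights as the reflections in \(0\) and in \(1\). So for each \(k\) some deck transformation takes \(\{0,1\}\) to \(\{k,k+1\}\). Let \(F^k\) and \(s_k\) be the corresponding translates of \(F\) and \(s_0\), for \(0\leq k<r\). The conclusion of Lemma \ref{Spheres}(a) is an open condition, so we may assume these families satisfy (G1).

Extend \(\vartheta_0,\dots,\vartheta_{r-1}\) to a neighborhood \(V\) of \(\widetilde Z\). Take \(V\) small enough to miss the ends of the \(F^k\) and the added balls, and small enough that the homotopies \(\vartheta_j\simeq\pm x_i\) of Lemma \ref{Theta} extend over the parts of \(F^k|_{N_i\times[0,1]}\) lying in \(V\). Choose a continuous function \(H:\widetilde X\to[0,r]\) which outside \(V\) equals the height \(h\), truncated to \([0,r]\).

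Let \(W\) be \([0,r]\times S^2\) with each sphere \(\{j\}\times S^2\), \(j\in\bZ\), collapsed to a point. It is a chain of \(r\) three-spheres, so it is homotopy equivalent to their wedge. Define
\[\Phi:\widetilde X\to W,\qquad \Phi=(H,\vartheta_j)\quad\text{where } j\leq H\leq j+1.\]
This is well defined and continuous, since \(H\) is an integer outside \(V\). Let \(\Phi_j\) be its projection to the \(j\)th sphere.

On \(N_i\times[0,1]\), the map \(\Phi_j\circ F^k\) is homotopic relative to the ends to \((H,\pm x_i)\), and \(H\) runs between \(k\) and \(k+1\). So its degree is zero if \(j\neq k\). If \(j=k\), the sign is \(+\) for one value of \(i\) and \(-\) for the other, by Lemma \ref{Spheres}(a). The antipodal map of \(S^2\) has degree \(-1\), so the two degrees are \(1\) and \(-1\) in some order. By Lemma \ref{Spheres}(c),
\[\deg(\Phi_j\circ s_k)=\pm\delta_{jk}.\]
Therefore \(\Phi\circ(s_0\vee\dots\vee s_{r-1})\) is a homotopy equivalence.
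\end{proof}

\section{Further Applications}

\begin{proof}[Proof of Theorem B]
Gray stability gives a fiber sequence
\[\cC(S^3,\zeta)\to\D^+(S^3)\to X,\]
and the homotopy groups of \(\D^+(S^3)\) are finitely generated. So for \(k\geq2\), the map \(\pi_{k+1}X\to\pi_k\cC(S^3,\zeta)\) has finitely generated kernel. By Theorem A, \(\pi_{k+1}X\) contains \(\pi_{k+1}(S^3)^r\) as a direct summand for every \(r\). The group \(\pi_{k+1}(S^3)\) is nonzero for every \(k\geq2\) \cite{IMW}, so \(\pi_{k+1}X\) is not finitely generated. For \(k=2n\), the rank of \(\pi_{k+1}(\bigvee^rS^3)\) is the dimension of the length \(n\) part of the free Lie algebra on \(r\) generators. This tends to infinity with \(r\).

Now let \(\bZ/p\) act through the circle \(\{(e^{is},e^{-is})\}\), with \(p\) odd. The quotient is \(L=L(p,p-1)\). The structure \(\zeta\), the family \(N_0\), and the null-homotopy of Lemma \ref{Spheres}(b) all descend to \(L\). The shrunken pages of the open books of \(c_1\) and \(c_2\) embed in \(L\) as bad disks. So the proof of Lemma \ref{Flexible} applies in \(L\), using bad disks which have a lift lying in a level.

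We can therefore construct \(F_1\) and \(F_2\) over \(N_0\), and the two balls, in \(L\). By Lemma \ref{Flexible}, their lifts to \(S^3\) give a sphere with the same degrees as \(s_0\). A loop of plane fields on \(L\) given by the generator of \(\pi_4(S^2)\) in a ball lifts to \(p\) times that generator, which is nonzero since \(p\) is odd. So the two reflections used in the proof of Theorem A also come from \(L\). Hence all the spheres \(s_k\) can be chosen to factor through the universal cover of the space of contact structures on \(L\), and Theorem A holds for \(L\). The homotopy groups of \(\D(L)\) are finitely generated \cite{HKMR}, and we conclude as before.
\end{proof}

\begin{corollary}
Let \(E\) be a component of the space of contact embeddings of the germ of an overtwisted disk into \((S^3,\zeta)\). Then \(\pi_kE\) is not finitely generated for any \(k\geq2\), and it has infinite rank for even \(k\geq 2\).
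\end{corollary}

\begin{proof}
The group \(\cC(S^3,\zeta)\) fibers over a union of components including \(E\). The fiber is the subgroup fixing an overtwisted disk, whose homotopy groups are finitely generated \cite{Dym2}.
\end{proof}

\begin{remark}
These results are lower bounds, and they do not determine the homotopy type of \(\Co(S^3,\zeta)\). The method is also specific to dimension three. It leaves open whether \(\Co^{OT}(M)\to\AC(M)\) is a weak equivalence when \(\dim M\geq5\).
\end{remark}

\end{document}
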